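\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Nm}{\mathcal N}
\newcommand{\Gal}{{\rm Gal}}

\begin{document}

\title{{\bf Orbits of all periods in outer billiards with corners}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.}
We consider the periodic orbits of a planar outer billiard that are not reflected exclusively in corners. If the convex boundary is piecewise $C^\infty$, these orbits, of all periods together, fill a set of Hausdorff dimension at most 1, and this bound is sharp. If it is piecewise $C^2$, those of any given period are nowhere dense. They have measure zero for a class of curves whose radius of curvature may have an arbitrary singular part. The proofs rest on a description of all relations among reflections in germs of curves.
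\bigskip

MSC: 37C83, 37C25, 12H05

Key words: Outer billiard, periodic orbit, Ivrii's conjecture, Galois group.

\section{Introduction}

The subject of this paper is the size of the set of periodic points of a planar outer billiard.

Let $\Gamma$ bound a convex body in $\R^2$. From an exterior point draw the supporting line that has $\Gamma$ on its left, and reflect the point in the point of contact. This defines the outer billiard map $F$; see \cite{Tab} for its history.

Ivrii \cite{Ivrii} conjectured that the periodic orbits of an inner billiard have measure zero. In the plane, this was proved for period 3 by Rychlik \cite{Rychlik} and for period 4 by Glutsyuk and Kudryashov \cite{GK}. The recent preprint \cite{Weyl}, which we do not use, addresses the full planar conjecture.

For outer billiards there is an evident exception. A composition of an even number of symmetries in corners of $\Gamma$ is a translation, and it may be the identity. We call an orbit a {\it corner orbit} if all its points of contact are corners. The question is whether the other periodic orbits are rare.

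Genin and Tabachnikov \cite{GT} settled period 3. Tumanov and Zharnitsky \cite{TZ} showed that an open set of period 4 points requires four corners forming a parallelogram. Tumanov \cite{Tum} found a short proof for piecewise $C^2$ curves. He also treated $(5,2)$-orbits and some $(6,2)$-orbits, where the second number is the winding number. Sharipova \cite{Shar} proved that the $(2k+1,k)$- and $(2k,k-1)$-orbits of a smooth strongly convex curve have empty interior. For period 3 in higher dimensions see \cite{Three1,Three2}.

We obtain three results on the periodic points whose orbits are not corner orbits. There is no restriction on the period or the winding number.
\begin{itemize}
\item If $\Gamma$ is piecewise $C^\infty$, these points form a set of Hausdorff dimension at most 1 (Theorem \ref{smooth}). The circle shows that this is optimal.
\item If $\Gamma$ is piecewise $C^2$, those of any given period are nowhere dense (Theorem \ref{C2}). This extends the theorems of \cite{TZ,Tum} to all periods.
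\item They have measure zero whenever the absolutely continuous part of the radius of curvature is smooth in a weak, measurable sense (Theorem \ref{singular}). This covers the generic convex curve in the sense of Baire.
\end{itemize}
We do not prove measure zero for every convex curve, or even for every $C^2$ curve.

As in \cite{GK,Glu}, we pass to analytic germs of curves. We show that a composition of reflections in such germs can be affine only for two obvious reasons: a reflection can be undone, and reflections in certain conics commute (Theorem \ref{free}). Convexity rules out the resulting cancellations. For algebraic curves the proof is by Galois theory, in the spirit of Cohen's theorem on translations and powers \cite{Cohen}. Transcendental curves can be deformed, and we use this to reduce to the algebraic case.

\section{Outer billiard and chains of reflections}

Let $z,z'$ be germs at $0\in\C^2$ of biholomorphic maps to the plane $\C^2$ with coordinates $x,y$. We move the base point whenever convenient, so ``nonzero'' means ``not identically zero''. Write
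\[
z=\gamma-ae,\qquad z'=\gamma+ae,\qquad e=(1,\theta).
\]
We call $(z,z')$ a {\it reflection} if $d\gamma=\rho\, e\,d\theta$ with $a$, $\rho$ and $d\theta$ nonzero. Then $\gamma$ is a function of $\theta$. It traces a curve, the {\it mirror}, which is neither a point nor a line. The tangent lines are $y=\theta x+h(\theta)$, and the first coordinate of $\gamma$ is $-h'(\theta)$. Both $z$ and $z'$ pull $dx\wedge dy$ back to $a\,da\wedge d\theta$. We put
\[
\mu=a^3/\rho .
\]
An affine map of the plane multiplies $\mu$ by its determinant. For a real outer billiard, $\mu$ is the curvature times $|ae|^3$, so $\mu>0$.

In suitable affine coordinates a smooth conic has the equation $u=c$, where $u=xy$ or $u=x^2-y$. The level curves of $u$ form its {\it pencil}, which is determined by the conic. A reflection in the conic preserves $u$. In the two cases it is given by
\begin{align}
&x'=\frac{1+\tau}{1-\tau}\,x, && \tau^2=1-u/c, && \mu=2c\tau^3;\label{central}\\
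&x'=x+2\tau, && \tau^2=u-c, && \mu=2\tau^3.\label{parabolic}
\end{align}

A {\it chain} is a sequence $z_0,\dots,z_n$ in which each $(z_{k-1},z_k)$ is a reflection, with data $\gamma_k,\theta_k$, etc. A {\it block} is a maximal run of consecutive reflections in conics of one pencil. The chain is {\it reduced} if $z_{k+1}\ne z_{k-1}$ for all $k$, and no block contains two reflections in the same conic with opposite values of $\tau$. In particular,
\begin{equation}\label{mu}
\text{a chain with $\mu_i+\mu_j\neq0$ for all $i,j$ is reduced.}
\end{equation}
The reflections of a block commute, so a chain that is not reduced can be shortened without changing its ends. Thus the next theorem describes all relations among reflections.

\begin{thm}\label{free}
In a reduced chain with $n\ge1$, the point $z_n$ is not an affine function of $z_0$.
\end{thm}

The proof occupies the next three sections.

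\section{One algebraic mirror}

The following result is due to Glutsyuk and Shustin \cite{GS}. We give a short proof of the complex version that we need. Its first paragraph is an argument of Tabachnikov \cite{Tab2}.

\begin{lemma}\label{integral}
Let $\gamma$ be an irreducible algebraic curve, not a line. If $f(\gamma+ae)$ is even in $a$ for some nonconstant polynomial $f$, then $\gamma$ is a conic.
\end{lemma}
\begin{proof}
The polynomial $f$ is constant on $\gamma$, say zero. Write $f=g^kg_1$, where $g$ is the irreducible equation of $\gamma$ and $g\nmid g_1$. Near a generic point of $\gamma$ put $G=gg_1^{1/k}$, $v=(G_y,-G_x)$, and $H(G)=d^2G(v,v)$. The function $G(\gamma+ae)$ has order 2 in $a$, so it is also even. Hence the derivative of $H(G)$ along $v$, which equals $d^3G(v,v,v)$, vanishes on $\gamma$. Thus $H(G)^k=g_1^3H(g)^k$ is a nonzero constant on $\gamma$, and $\gamma$ has no singular points or flexes in $\C^2$.

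At a place at infinity with local parameter $s$, choose affine coordinates with $x\sim s^{-p}$, $y\sim s^{-q}$, where $p>0$, $p>q$, $q\ne0$. The cubic differential $\det(d\gamma,d^2\gamma)$ has order $-p-q-3$ there, and order 0 at finite places. Therefore
\begin{equation}\label{genus}
\sum(p+q+3)=6-6\,{\rm genus}(\gamma).
\end{equation}

We claim that $p+q\ge0$ at each of these places. Suppose $\beta=-q/p>1$. Give $x,y$ the weights $p,q$. The part of $f$ of top weight $w$ is $x^{w/p}A(x^\beta y)$ with a polynomial $A\ne0$. Letting $s\to0$, we see that
\[
(1+\tau)^{w/p}A(\psi(\tau)),\qquad \psi(\tau)=(1+\tau)^\beta(1-\beta\tau),
\]
is even in $\tau$, and that $A$ has a root of some order $l\ge1$ at 1. We have $\psi'=-\beta(\beta+1)\tau(1+\tau)^{\beta-1}$. The coefficient of $\tau^{2l+1}$ gives $w/p=-2l(\beta-1)/3<0$, so $A(0)=0$. Write the largest root of $A$ in $[0,1)$ as $\psi(\tau)$ with $0<\tau\le1/\beta$. Then $\psi(-\tau)$ is a root too, and $\psi(\tau)<\psi(-\tau)<1$. This contradiction proves the claim.

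By \eqref{genus}, there is either one place at infinity with $p+q=3$, or there are two with $p+q=0$. In the first case $y$ must have a pole, so $(p,q)=(2,1)$ and $\gamma$ has degree 2. In the second case the coordinate $y$ of each place has its only pole at the other place. So the two values of $p$ agree, and the product of these two coordinates is constant on $\gamma$.
\end{proof}

For nonzero elements of a field, we write $P\equiv Q$ and say that they are {\it congruent} if $P/Q$ is a square in that field.

Let $\gamma$ be an algebraic mirror other than a conic. Its {\it class} $m$, the degree of the dual curve, is at least 3. Put $K=\C(\theta,h)$, $X=K(a)$ and $E=\C(z)$. Then $X=E(\theta)$ has degree $m$ over $E$. Let $\theta^1,\dots,\theta^m$ be the conjugates of $\theta$, let $z^1,\dots,z^m$ be the corresponding reflections of $z$, and put $Y=E(\theta^1,\dots,\theta^m)$. The monodromy group of a generic line section of an irreducible plane curve is the symmetric group \cite[III.1]{ACGH}, so $\Gal(Y/E)=S_m$.

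The quadratic subfield of $Y$ is $E(\sqrt{\delta(z)})$ for a squarefree polynomial $\delta$, the {\it discriminant}. Apart from tangent lines, $X$ is ramified in $\C^2$ only over $\gamma$, where the inertia is a transposition. So the curve $\delta=0$ consists of $\gamma$ and possibly some lines. By the symmetry $a\mapsto-a$, the same statements hold over $\C(z')$, with the same $\delta$. Since $\Gal(Y/E(\theta^1,\theta^2))=S_{m-2}$,
\begin{equation}\label{two-roots}
\text{if $P\in E(\theta^1,\theta^2)$ is a square in $Y$, then $P\equiv1$ or $P\equiv\delta(z)$ in $E(\theta^1,\theta^2)$.}
\end{equation}

\begin{lemma}\label{one}
{\rm(i)} If $P$ is a rational function and $P(z^1)\equiv P(z^2)$ in $E(\theta^1,\theta^2)$, then $P$ is a square.

{\rm(ii)} $\delta(z^1)\not\equiv\delta(z^2)$ in $Y$.

{\rm(iii)} If $m=3$, then $\delta(z^1)\delta(z^2)\delta(z^3)$ is not a square in $E$.
\end{lemma}
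\begin{proof}
An {\it edge} is a place of $X$ that is trivial on $K$ and has $a\ne0,\infty$. Along an edge, $z$ and $z'$ trace irreducible curves, which we call {\it neighbors}. Both projections are unramified there, because $a\,da\wedge d\theta\neq0$.

No finite nonempty set of curves is closed under taking neighbors. Indeed, let $f$ be the product of their equations. The nonzero roots $a$ of $f(\gamma+ae)$ would be simple and symmetric about 0, and the order at 0 is 0 or 2. This contradicts Lemma \ref{integral}.

(i) Two edges over a curve $B$ correspond to two roots fixed by an inertia group over $B$. The field generated by these roots is unramified at that place. By double transitivity, the orders of $P$ along all neighbors of $B$ have the same parity. So the curves along which $P$ has odd order, together with their neighbors, form a closed set, which must be empty.

(ii) Otherwise, by \eqref{two-roots}, the same parity argument applies to $P=\delta$ at every curve $B$ not contained in $\delta=0$. Then the components of $\delta=0$ and their neighbors form a closed set.

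(iii) The odd part of the divisor of $\delta(z')$ consists of the edges over $\delta=0$. We show that their images under $z$ do not cancel modulo 2.

Suppose that the three tangents from some point of $\C^2$ all belong to one place of $\gamma$. At this point $\gamma$ has a cusp $(s^2,s^3)+\dots$ or a flex $(s,s^3)+\dots$, and near it only the edges passing through this place with $a=0$ matter. At a cusp there is one such edge, with image $(7s^2/4,17s^3/8)+\dots$. At a flex there are two, over $\gamma$ and over the flex tangent, with images $(4s,10s^3)+\dots$ and $(4s/3,2s^3)+\dots$. These branches are distinct and injectively parametrized, so they do not cancel.

The flex tangents of a smooth or nodal cubic are not concurrent. So such a point exists unless the dual cubic is cuspidal and both the cusp and the flex of $\gamma$ lie at infinity. Then $\gamma$ is affinely equivalent to $x^2y=1$, and $\delta=y(x^2y-1)$. The two edges map birationally onto the distinct curves $x^2y=-25/2$ and $x^2y=1/2$.
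\end{proof}

\section{The case of algebraic mirrors}

In this section all chains are reduced and all mirrors are algebraic. A {\it step} is a block or a single reflection in a mirror other than a conic. We renumber the points so that step $k$ leads from $z_{k-1}$ to $z_k$. Let $X_k$ be the field generated over $\C$ by the points of step $k$, and put
\[
E_k=\C(z_k),\qquad L_{i,j}=X_i\cdots X_j,\qquad L_{i+1,i}=E_i .
\]
Let $Y_k$ be the Galois closure of $X_k$ over $E_k$. All statements below also apply to the reversed chain.

Suppose a block uses distinct conics $u=c_1,\dots,c_r$, the $l$-th one $n_l$ times. Its field is obtained from either end by adjoining $\tau_1,\dots,\tau_r$, with Galois group $(\Z/2)^r$. Its {\it discriminants} are the nonempty products of distinct factors $u-c_l$.

\begin{prop}\label{key}
Consider steps $0,1,\dots,\ell$, where $\ell\ge1$, and let $Q$ be a discriminant of step $0$. Then $Q(z_0)$ is not congruent in $L_{1,\ell}$ to an element of $E_\ell$. If $\ell\ge2$ and the mirror of step $\ell$ has class $3$, it is not congruent to an element of $X_\ell$ either.
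\end{prop}

The proof is by induction on $\ell$. We first draw some consequences from the hypothesis of induction. By the {\it full group} of step 1 we mean $\Gal(Y_1/E_1)$, except when steps 1 and 2 have the same mirror. In that case $\theta_1$ and $\theta_2$ are distinct conjugates over $E_1$, and the full group is $\Gal(Y_1/X_2)=S_{m-1}$.

\begin{lemma}\label{galois}
Assume Proposition \ref{key} for all lengths less than $\ell$. Then any steps $1,\dots,c$ with $c\le\ell$ have the following properties.

{\rm(a)} The group of $Y_1L_{2,c}$ over $L_{2,c}$ is full.

{\rm(b)} If $g\in E_0$ is a square in $L_{1,c}$, it is a square in $X_1$. If step $1$ has class $3$ and $g\in X_1$ is a square in $L_{1,c}$, $c\ge2$, then $g$ is a square in $L_{1,2}$.

{\rm(c)} Let the full group of step $1$ be $S_\nu$, $\nu\ge3$. Suppose that the conjugates of $P$ over $L_{2,c}$ are congruent in $Y_1L_{2,c}$. If $P\in X_1$, they are congruent in $Y_1$. If $P\in L_{1,2}$, they are congruent in $Y_1X_2$.
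\end{lemma}
\begin{proof}
(a) We may assume that $c\ge3$, or that $c=2$ and the mirrors differ. By induction on $c$, the Galois closures of steps 1 and $c$ have full groups over $L_{2,c-1}$. If they were not linearly disjoint, they would share a quadratic subextension. So discriminants of these two steps would be congruent in $L_{2,c-1}$. For $c\ge3$ this contradicts the proposition. For $c=2$ it is impossible because the discriminants have different nonlinear components.

We have shown that the closures are linearly disjoint. Consequently, every quadratic subextension of $L_{1,c}/L_{1,c-1}$ or of $Y_1L_{2,c}/Y_1L_{2,c-1}$ is generated by the square root of a discriminant $\Delta(z_{c-1})$ of step $c$.

(b) For the least $c$ such that $g$ is a square in $L_{1,c}$, if $c\ge 2$ we get $g\equiv\Delta(z_{c-1})$ in $L_{1,c-1}$. Apply the proposition to the reversed chain.

(c) We lower $c$ one unit at a time. Suppose that the conjugates $P^1,P^2$ are not congruent in $Y_1L_{2,c-1}$. Then $P^1P^2\equiv\Delta\not\equiv1$ in that field. Applying a 3-cycle, we get $P^2P^3\equiv P^3P^1\equiv\Delta$. The product of the three congruences is $1\equiv\Delta$, a contradiction.
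\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Suppose $Q(z_0)\equiv f$ in $L_{1,\ell}$, with $f$ as in the statement. Then $f\in L_{2,\ell}$. If $\ell\ge2$, then also $f\in L_{3,\ell}$, unless $\ell=2$ and step 2 has class 3. Let $Q^1=Q(z_0),Q^2,\dots$ be the conjugates over $L_{2,\ell}$.

We will use the following observation twice. Suppose $L_{1,\ell}=L_{2,\ell}(\sqrt D)$ and $Q^1\ne Q^2$. Taking the norm gives $Q^1Q^2=s^2$ with $s\in L_{2,\ell}$. We have
\begin{equation}\label{Ppm}
P_\pm:=Q^1+Q^2\pm2s,\qquad Q^1P_\pm=(Q^1\pm s)^2,\qquad P_+P_-=(Q^1-Q^2)^2\equiv D .
\end{equation}
Hence one of $P_\pm$ is congruent to $f$ already in $L_{2,\ell}$. We choose the sign of $s$ so that it is $P_+$.

\medskip\noindent
{\it Case 1: the full group of step $1$ is $S_\nu$, $\nu\ge3$.}
Let $\delta$ be the discriminant of step 1. By Lemma \ref{galois}(c), $Q^1\equiv Q^2$ in $Y_1$. By \eqref{two-roots} and Lemma \ref{one}(i), we have $m\ge4$ and
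\[
Q(z^1)Q(z^2)\equiv\delta(z_1)\quad\text{in }E_1(\theta^1,\theta^2)
\]
for any two roots. If $\nu=m$, this is impossible: the left side is a square in $L_{2,\ell}(\theta^1,\theta^2)$ and the right side is not.

So steps 1 and 2 have the same mirror, and we can take $z^1=z_0$, $z^2=z_2$. Then $\delta(z_1)\equiv fQ(z_2)$ in $L_{1,\ell}$. This also holds in $L_{2,\ell}$, because $L_{1,\ell}/L_{2,\ell}$ has no quadratic subextension. Since $fQ(z_2)\in L_{3,\ell}$, Lemma \ref{galois}(c) for steps $2,\dots,\ell$ contradicts Lemma \ref{one}(ii).

\medskip\noindent
{\it Case 2: steps $1$ and $2$ have the same mirror of class $3$.}
Let $\delta$ be its discriminant, so that $D=\delta(z_1)$. Let $\Nm\in E_1$ be the norm of $Q(z_0)$ from $X_1$. The element $Q^1Q^2=\Nm/Q(z_2)$ of $X_2$ is a square in $L_{2,\ell}$. By Lemma \ref{galois}(b),
\[
\Nm\equiv Q(z_2)\Delta(z_2)\quad\text{in }X_2,
\]
where either $\Delta=1$, or $\Delta$ is a discriminant of step 3 and $\Delta(z_2)$ is a square in $L_{2,3}$. By Lemma \ref{one}(i), $Q\Delta$ is a square. Hence $\ell\ge3$, $Q=\Delta$ up to a constant, and $\Nm$ is a square in $E_1$.

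Since $L_{2,3}/X_2$ has a quadratic subextension, step 3 either has the same mirror again or is a block. The former contradicts Lemma \ref{one}(iii). In the latter case $s\in L_{2,3}\setminus X_2$; in particular $Q^1\neq Q^2$. By Lemma \ref{galois}(c), the conjugates of $P_+$ over $X_3$ are congruent in $Y_2X_3$. An automorphism of $Y_2X_3$ over $Y_2$ changes the sign of $s$, so the same is true of $P_-$, and hence of $\delta(z_1)\equiv P_+P_-$. By Lemma \ref{galois}(c) again, the conjugates of $\delta(z_1)$ are congruent in $Y_2$. This contradicts Lemma \ref{one}(ii).

\medskip\noindent
{\it Case 3: step $1$ is a block.}
Let $T$ be the generic member of its pencil, over the algebraic closure of $\C(u)$. The coordinate $x$ identifies $T$ with the multiplicative or the additive group. By \eqref{central} and \eqref{parabolic}, the $l$-th conic acts on $T$ as a shift $\phi_l$ of infinite order. Let $[P]$ denote the divisor modulo 2 of a function $P$ on $T$. The norm $\Nm\in E_1$ of $Q(z_0)$ satisfies
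\begin{equation}\label{norm}
[\Nm]=\prod_l(\phi_l^{n_l}+\phi_l^{-n_l})\,[Q].
\end{equation}
Each factor acts injectively on divisors modulo 2. Also $[Q]\ne0$, because no mirror of step 0 belongs to the pencil. So $\Nm$ is not a square in $E_1$, while it is a square in $L_{2,\ell}$. By Lemma \ref{galois}(b), step 2 is a block, and $\Nm\equiv\Delta(z_1)$ for one of its discriminants.

Fix $l$. By \eqref{norm}, for every point $z=(x,y)$ of $[\Delta]$ there is an integer $p\ne0$ such that $z'=\phi_l^{2p}z$ is also a point of $[\Delta]$. We determine when this can happen.

Let $u=xy$, and take a valuation $v$ with $v(u)=1$. On a smooth conic, $xy$ can vanish only at finite points, since the contact with an asymptote has order exactly 2. Hence $v(x),v(x')\in[0,1]$. But they differ by $2|p|$ according to \eqref{central}. So this case does not occur.

Thus we may assume that $u=x^2-y$ and $c_l=0$. Then $x'=x+4p\tau$, where $\tau^2=u$. For a point of $T$ put $\sigma=\lim_{u\to\infty}x/\sqrt u$. On the conics of a pencil $y=\lambda x^2+\beta x+{\rm const}$ we have $\sigma^2=1/(1-\lambda)$. On an infinite branch of any other conic, $x$ is bounded or $y=O(x)$. So for the conics of one pencil
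\begin{equation}\label{sigma}
\text{either $\sigma^2$ takes a single value $1/(1-\lambda)$, or $\sigma\in\{0,\pm1\}$.}
\end{equation}
For $\Delta$ the second alternative is excluded by $\sigma'=\sigma+4p$. The value $\lambda=1$ would make $x'-x$ constant, so $\lambda\ne1$, and an affine map preserving $u$ makes $\beta=0$. Then
\[
\tau^2=(1-\lambda)x^2-c=(1-\lambda)x'^2-c'.
\]
Subtracting these equations gives $x+x'={\rm const}/\tau$. Adding them then gives $x+x'=0$, $c=c'=0$, and $\lambda=1-1/(4p^2)$. Therefore $\Delta=0$ is the single parabola $y=\lambda x^2$. It is tangent to the $l$-th conic and to no other member of the first pencil. Since $l$ was arbitrary, the block of step 1 uses only one conic, say $n$ times.

Take $p>0$. The divisor $[\Delta]$ consists of the points $x=\pm2p\tau$. By \eqref{norm}, $[Q]$ consists of the points $x=2k\tau$ with $k=p-n,p-3n,\dots,n-p$. They lie on the line $x=0$ for $k=0$, and on the parabola $y=(1-1/(4k^2))x^2$ otherwise. Since $Q$ is a discriminant, exactly one value of $|k|$ occurs and it is not 0. Hence $p=2n$, and $Q=0$ is the parabola $x^2=4n^2u$.

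We now use \eqref{Ppm}, with $D=u(z_1)$ and $P_\pm\in X_2$. As $f\in L_{3,\ell}$, the norm $\Nm'\in E_2$ of $P_+$ is a square in $L_{3,\ell}$. By Lemma \ref{galois}(b), either $\Nm'$ is a square, or step 3 is a block and $\Nm'$ is congruent to one of its discriminants.

On the other hand, we can compute $[\Nm']$ on the generic member of the second pencil $\tilde u=x^2-y/\lambda$. Let $\tilde\tau_j,\tilde n_j$ be the data of step 2, with $\tilde\tau_1^2=\tilde u$. Off the parabola $y=x^2$, step 1 is unramified. So there $P_\pm$ has odd order exactly where $Q(z_0)=0$, that is, at the point $z_1$ with $x=0$. The parabola $y=x^2$ gives two more points, $x=\pm\xi\tilde\tau_1$, where $\xi^2=\lambda/(\lambda-1)<0$. Both occur in $[P_+P_-]$. Changing the sign of $\tilde\tau_1$ interchanges these points, and it interchanges $P_+$ and $P_-$. So exactly one of them occurs in $[P_+]$, say $x=\xi\tilde\tau_1$. Therefore $[\Nm']$ consists of the points
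\[
x=2\sum\tilde n_j\tilde\tau_j,\qquad x=\xi\tilde\tau_1+2\sum\tilde n_j\tilde\tau_j
\]
and their conjugates. These are distinct, as the $\tilde\tau_j$ are linearly independent over $\C$. The limits of $x/\sqrt{\tilde u}$ at these points include the numbers $2\sum\tilde n_j\ge2$ and $\xi+2\sum\tilde n_j$, whose squares differ. This contradicts \eqref{sigma}.
\end{proof}

Lemma \ref{galois}(a) now holds for all lengths. The conjugates of $z_\ell$ under the full group of the last step are distinct. So $z_\ell$ is not a rational function of $z_0$, and Theorem \ref{free} is proved for algebraic mirrors.

\section{The case of transcendental mirrors}

We return to the numbering by single reflections. For any mirror put $K=\C(\theta,h,h',h'',\dots)$ and $X=K(a)$. We define $E_k$ and $L_{i,j}$ as before. Write $z=(x,y)$. Since $\theta_y=1/(x+h')=-1/a$, the field $X$ is generated over $\C(z)$ by $\theta$ and its derivatives. The same holds for $z'$. Hence $L_{i,j}$ is closed under differentiation in any of $z_{i-1},\dots,z_j$.

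The {\it order} $d$ of the mirror is the transcendence degree of $X$ over $\C(z)$. It vanishes exactly for algebraic mirrors. If $0<d<\infty$, then $h$ solves an irreducible algebraic differential equation of order $d$, and $\theta,h',\dots,h^{(d-1)}$ is a transcendence basis of $X/\C(z)$. We call these $d$ quantities the {\it coordinates of the mirror at $z$}.

We use the classical theorem that a holomorphic function which is rational (algebraic) in each variable separately is rational (algebraic) \cite[Ch.~IX]{BM}.

\begin{lemma}\label{disjoint}
Let $L\supset\C(z)$ be a field of meromorphic germs closed under $\partial_x$ and $\partial_y$. If $\theta$ is transcendental over $L$, then $L$ and $X$ are linearly disjoint over $\C(z)$.
\end{lemma}
\begin{proof}
The derivation $\partial=\partial_x+\theta\partial_y$ annihilates $K$ and preserves $L(\theta)$. Let $R\in L(\theta)$ and $\partial R=0$. This identity holds with $\theta$ as an independent variable, so $R$ is locally a function on the space of lines. It is rational on every pencil with center in an open set. Describe a line by its ordinates $y_1,y_2$ over two close abscissas. Then $R$ is rational in each of them, so $R\in\C(\theta,h)$.

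A differential field is linearly disjoint, over its own constants, from the constants of any extension. So $L(\theta)$ and $K$ are linearly disjoint over $\C(\theta,h)$. Since $X=K(x)$ and $\C(\theta,h,x)=\C(z,\theta)$, the lemma follows.
\end{proof}

The next lemma is related to Tabachnikov's theorem on commuting outer billiards \cite{Tab3}.

\begin{lemma}\label{foliation}
Let the holomorphic curves $\gamma^s=\{f=s\}$, without flexes, foliate a neighborhood of a point. Consider an equivalence relation under which the two reflections of $w$ in $\gamma^s$ are equivalent for all nearby $w$ and $s$. Then either some class has an interior point, or the curves are conics.
\end{lemma}
\begin{proof}
Let $w=\gamma^s-ae$ and $z=\gamma^s+ae$. The pair $(z,a)$ determines $s$ and $\theta$, and the other reflection of $w$ is $z^*=z-4ae+O(a^2)$. As $a$ varies, $z^*$ traces a smooth curve $C_z$ in the class of $z$, tangent at $z$ to the foliation. If $C_z$ is somewhere transversal to the foliation, the curves $C_{z'}$, $z'\in C_z$, cover an open set. So we may assume $f(z^*)=f(z)$.

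For fixed $s$ this means that $f(\gamma^s+ae)=\tilde f(\gamma^s-ae)$ with a holomorphic $\tilde f$. Replacing $a$ by $-a$, we see that $(f-\tilde f)(\gamma^s+ae)$ is odd in $a$. But a nonzero function of $z$ has even order in $a$ for generic $\theta$. Hence $\tilde f=f$.

So the reflection in $\gamma^s$ preserves $f$ and the area, and it commutes with the Hamiltonian flow of $f$. Parametrize a leaf $\zeta(t)$ by this flow. For each small $\varepsilon$, the chords joining $\zeta(t\pm\varepsilon)$ touch a fixed leaf at their midpoints. Therefore
\[
\det\bigl(\zeta'(t+\varepsilon)+\zeta'(t-\varepsilon),\ \zeta(t+\varepsilon)-\zeta(t-\varepsilon)\bigr)=0 .
\]
The coefficient of $\varepsilon^3$ gives $\zeta'''=\kappa\zeta'$. That of $\varepsilon^5$ gives $\det(\zeta',\zeta^{(5)})=0$, that is, $\kappa'=0$. So $\zeta$ is a conic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
Take a shortest counterexample. It has a transcendental mirror. If $j$ is the last one, then $z_j$ is algebraic over $E_n=E_0$, so $\theta_j$ is algebraic over $L_{1,j-1}$. Among all pairs $i<j$ such that $d_j>0$ and $\theta_j$ is algebraic over $L_{i,j-1}$, choose one with $j-i$ minimal. Put $M=L_{i+1,j-1}$. Then $X_j$ is algebraic over $MX_i$, while $\theta_j$, and hence $\theta_i$, is transcendental over $M$. Lemma \ref{disjoint} applies to both mirrors over $M$.

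\medskip\noindent
{\it The functions $\theta_i$ and $\theta_j$ are independent.}
Otherwise the map $G:z_i\mapsto z_{j-1}$ sends the tangent lines of mirror $i$ to lines. So $\det(G'e,G''(e,e))=0$ for $e=(1,\theta_i)$. The coefficients of this cubic lie in $M$, so it vanishes identically. Then $G$ is projective and preserves area, so it is affine. By the minimality of $n$, we have $j=i+1$. But then $\theta_i=\theta_j$ and $z_j=z_{i-1}$, and the chain is not reduced.

\medskip\noindent
{\it The orders $d_i$ and $d_j$ are finite.}
We have $d_j\le d_i$. Suppose $d_i=\infty$, so that $v_0=\theta_i$, $v_1=h_i'$, $v_2=h_i''$, \dots\ are algebraically independent over $M$. Let $r$ be the least index such that $\theta_j$ is algebraic over $M(v_0,\dots,v_r)$. Differentiate this relation along the tangent lines of mirror $j$. Then $\partial\theta_j=0$, $\partial v_0=b/a_i$ with $0\ne b\in M(\theta_i,\theta_j)$, and $\partial v_l=v_{l+1}\partial v_0$ for $l\ge1$. As $a_i-v_1\in M$, we find that $v_{r+1}$ is algebraic over $M(v_0,\dots,v_r)$, a contradiction.

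\medskip\noindent
{\it Some mirror between $i$ and $j$ is transcendental.}
Otherwise $MX_iX_j$ has transcendence degree $d_i+2$ over $\C$. But $K_i$ and $K_j$ consist of functions of independent variables, so $K_iK_j$ has transcendence degree $d_i+d_j+2$.

\medskip
Let $k$ be the last such mirror. Then $z_{j-1}=A(z_k)$ with an algebraic map $A$. By the minimality of $j-i$ and Lemma \ref{disjoint}, $L_{i,k}$ is the field of fractions of
\begin{equation}\label{tensor}
X_i\otimes_{E_i}L_{i+1,k-1}\otimes_{E_{k-1}}X_k .
\end{equation}
This allows us to vary mirrors $i$ and $k$, and to let $a_k$ tend to zero.

\medskip\noindent
{\it The deformation.}
Regard the middle factor of \eqref{tensor} as a field of fixed functions of $w=z_{k-1}$ in a ball $U$. Replace mirror $i$ by a local general solution of its equation, with parameter $c\in\C^{d_i}$. Let $I(c,w)$ be its coordinates at $z_i(w)$. Replace mirror $k$ by a family $\gamma^s(\theta)$: a local general solution of its equation if $d_k<\infty$, and its translates if $d_k=\infty$. The two components of $\gamma_k$ are algebraically independent. So we can work near a generic $(s,\theta)$ with $\gamma^s(\theta)\in U$, at which $(s,\theta)\mapsto\gamma^s(\theta)$ is a submersion. We put $w=\gamma^s(\theta)-ae$, with $a$ near 0.

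The transcendence bases of the outer factors of \eqref{tensor} remain algebraically independent over the functions of $w$. For finite orders this is because, together with $w$, they are generically local coordinates. For translates it is because $\theta$ and $a$ are free variables for fixed $w$, while $h'',h''',\dots$ are algebraically independent over $\C(\theta)$. We thus obtain an embedding of $L_{i,k}$ in the meromorphic germs in $(c,s,\theta,a)$ that commutes with differentiation in $w$. Near a generic point of $\{a=0\}$ it extends to the finite extension $L_{i,j}$, with values meromorphic in $c,s,\theta$ and a root $b$ of $a$. There $A$ is biholomorphic.

Consider the line of slope $\theta_j$ through $A(\gamma^s(\theta)+ae)$. Near a generic point of $\{b=0\}$, it depends holomorphically on all the variables. For fixed $c,s$ it has rank 1 as a function of $(\theta,b)$, since $h_j$ is a function of $\theta_j$. The curve $A(\gamma^s)$ is not straight for generic $s$, because this would be an algebraic differential equation that $\gamma_k$ does not satisfy. So for $b=0$ our line moves with $\theta$. By the rank theorem, all these lines form one smooth curve $\Lambda(c,s)$ in the dual plane. It solves the equation of mirror $j$.

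Let $J(\Lambda,z)$ denote the coordinates of a solution $\Lambda$ at $A(z)$. For generic fixed $s,\theta,b$,
\begin{equation}\label{JI}
J\bigl(\Lambda(c,s),\gamma^s(\theta)+ae\bigr)\ \text{ is an algebraic function of }\ I\bigl(c,\gamma^s(\theta)-ae\bigr).
\end{equation}
Its degree is bounded. Its rank is $d_j$, because the coordinates of mirror $j$ are algebraically independent over $M$. In particular, as $c$ varies, $\Lambda(c,s)$ fills an open set of solutions, and its envelope is not the fixed curve $A(\gamma^s)$. After moving the base point within $\{b=0\}$, we may assume that the jet of $\Lambda$ there is a regular point of the equation, and that $A(\gamma^s(\theta))$ is not the point of tangency. Then, for all $z$ near $\gamma^s(\theta)$, the maps $J(\cdot,z)$ are charts on one connected open set of solutions.

\medskip\noindent
{\it The contradiction.}
Call $z$ and $z^*$ equivalent if the transition between their charts is algebraic. By \eqref{JI}, the two reflections of $w$ in $\gamma^s$ are equivalent for generic $w,s$. Since the degrees are bounded, this holds for all nearby $w,s$. Choose a one-parameter subfamily of the $\gamma^s$ that foliates a neighborhood. A generic $\gamma^s$ is not a conic, because $\gamma_k$ does not satisfy the differential equation of conics. By Lemma \ref{foliation}, there is an open set of points equivalent to one point $z^\circ$.

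A component of $J(\cdot,z^\circ)$ is a nonconstant first integral of the equation of mirror $j$. As a function of $\theta,h,\dots,h^{(d_j-1)}$, it is algebraic on the hyperplane $h=y-\theta x$ for an open set of $(x,y)$. With $y_1,y_2$ as in Lemma \ref{disjoint}, it is separately algebraic in $y_1,y_2,h',\dots,h^{(d_j-1)}$, hence algebraic. The coefficients of its minimal polynomial over $K_j$ are annihilated by $d/d\theta$, so they lie in $\C$. Thus the integral is constant, a contradiction.
\end{proof}

\section{Convexity}

We use convexity through the inequality $\mu>0$. The definition of a reflection makes sense for formal power series. We call a real formal reflection {\it positive} if $a$, $\rho$, $d\theta$ do not vanish at the origin and $\mu(0)>0$.

\begin{prop}\label{formal}
For every $n$ there is $N(n)$ with the following property. Consider a composition of at most $n$ formal maps, each of which is a symmetry in a point or a positive reflection. If at least one is a reflection, the composition has a nonzero Taylor coefficient of order between $2$ and $N(n)$.
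\end{prop}
\begin{proof}
If $z_k=2p-z_{k-1}$ is a symmetry, replace $z_l$ by $2p-z_l$ for all $l\ge k$. This removes the symmetry, keeps every $\mu_l$, and changes the composition by an affine map. So we may assume that there are only reflections.

Let $\Pi=\prod_k\rho_k\prod_{i<j}(a_i^3\rho_j+a_j^3\rho_i)$. We claim that no complex formal chain with $\Pi(0)\ne0$ has an affine composition. Indeed, the components of its points generate a finitely generated differential field over $\Q$. By Seidenberg's embedding theorem \cite{Seid,PPR}, every such field is isomorphic to a field of meromorphic germs. Being a chain, and having an affine composition, are expressed by differential equations and inequations. So we would contradict \eqref{mu} and Theorem \ref{free}.

The Taylor coefficients of the composition are polynomials in the values at the origin of $\theta_k$, $a_k^{\pm1}$ and $d^l\rho_k/d\theta_k^l$, $l\ge0$. These values can be prescribed freely. The Nullstellensatz holds for countably generated algebras over $\C$. So a power of $\Pi(0)$ lies in the ideal generated by finitely many coefficients of order at least 2. Finally, $\Pi(0)\ne0$ for positive reflections.
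\end{proof}

\section{The case of a piecewise smooth curve}

Let $\Gamma$ consist of finitely many closed regular $C^2$ arcs. Let $Z$ be the union of the tangent lines at the points of zero curvature and at the ends of the arcs. By Sard's theorem, $Z$ is closed and has measure zero. Off $Z$, the map $F$ is locally a symmetry in a corner or a $C^1$ reflection with $\mu>0$.

\begin{thm}\label{smooth}
Let $\Gamma$ be convex and piecewise $C^\infty$. The periodic points whose orbits are not corner orbits form a set of Hausdorff dimension at most $1$.
\end{thm}
\begin{proof}
The critical values of a $C^\infty$ function of one variable have Hausdorff dimension 0. Hence so do the directions of the lines of $Z$. A supporting line is a Lipschitz function of its direction, so $\dim Z\le1$. As $F$ is a local diffeomorphism off $Z$, the same bound holds for the set of orbits that meet $Z$.

Let $z$ be any other period $n$ point whose orbit is not a corner orbit. By Proposition \ref{formal}, $F^n-{\rm id}$ vanishes at $z$ to a finite order $l\ge1$. So $z$ is a regular point of the zero set of a derivative of order $l-1$ of one of its components. All such points are covered by countably many smooth curves.
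\end{proof}

\begin{remark}{\rm
Corner orbits are easy to describe. For odd $n$, a sequence of corners $p_1,\dots,p_n$ carries at most one period $n$ orbit. For even $n$ it can carry one only if $\sum(-1)^kp_k=0$, and if that orbit avoids $Z$, all nearby orbits are periodic. Thus the period $n$ points have positive measure if and only if $n$ is even and there is a period $n$ corner orbit avoiding $Z$. For $n=4$ the corners form a parallelogram. By the same proof, this criterion holds for piecewise $C^{N(n)+1}$ curves.
}\end{remark}

\section{The case of a piecewise $C^2$ curve}

We show that an open set of periodic points forces the mirrors to be smooth. The first step is the following lemma.

\begin{lemma}\label{Lip}
Let $\theta_1,\dots,\theta_p$ be $C^1$ submersions near $0\in\R^2$ with pairwise independent differentials. Let $f=(f_k\circ\theta_k)$, where the $f_k$ are continuous. Suppose that $\Phi(z,f(z))=0$, where $\Phi\in C^1$ and all $c_k=\partial\Phi/\partial f_k(0,f(0))$ are nonzero. Suppose also that the $\nabla\theta_k$ are Lipschitz functions of $(z,f(z))$. Then $f$ is Lipschitz near $0$.
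\end{lemma}
\begin{proof}
Assume $f(0)=0$. Let $B$ be a small disc on which $|f|\le\varepsilon$ and $|\partial\Phi/\partial f_k-c_k|\le\varepsilon$. Let $r(z)$ be the distance to $\partial B$. For fixed $t>0$ put
\[
W=\sup\{r(z)|f(z')-f(z)|:\ z,z'\in B,\ |z'-z|\le t\}<\infty .
\]
It suffices to prove $W=O(t+\varepsilon W)$, with a constant independent of $t$ and $\varepsilon$. The points with $r(z)=O(t)$ contribute $O(t)$, so let $r=r(z)$ be much larger than $t$.

By symmetry, it suffices to estimate the increment of $f_1$. Use coordinates $(u,v)$ with $u=\theta_1$ and $v$ linear, and let $u,u'$ be the values of $\theta_1$ at $z,z'$. Let $\chi(v)$ be a bump function of integral 1, supported within a small multiple of $r$ from $v(z)$. For such $v$, the increment $\Delta f$ between $(u,v)$ and $(u',v)$ is $O(W/r)$. The equation gives
\[
\sum c_k\Delta f_k=O(t+\varepsilon W/r).
\]
Integrate against $\chi(v)\,dv$. For $k\ne1$ take $\theta_k$ as the variable of integration. The $k$-th term becomes the integral of $c_kf_k$ against the increment of $\chi/|\partial_v\theta_k|$ at fixed $\theta_k$. This increment is $O((t+W)/r^2)$, on an interval of length $O(r)$. Hence $r|f_1(u')-f_1(u)|=O(t+\varepsilon W)$.
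\end{proof}

\begin{thm}\label{C2}
Let $\Gamma$ be convex and piecewise $C^2$. For every $n$, the period $n$ points whose orbits are not corner orbits form a nowhere dense set.
\end{thm}
\begin{proof}
The points whose first $n$ iterates avoid $Z$ form an open dense set, in which our set is relatively closed. So suppose that our set contains a disc of such points. On this disc the $z_k=F^k(z)$ are $C^1$ and the $\rho_k$ are continuous. We choose coordinates in which no side is vertical.

Call an index $k$ {\it rough} if the $k$-th map is a reflection whose mirror is not $C^\infty$ on any subarc. After shrinking the disc, all other maps are $C^\infty$. We may also assume that for any two rough indices the foliations $\theta_k={\rm const}$ either coincide or are everywhere transversal. By Proposition \ref{formal}, there is a rough index. Since $\theta_{k+n}=\theta_k$, there are rough $i<j$ with the same foliation. Choose them with $j-i$ minimal.

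Use $z=z_i$ as the variable, and put $G(z)=z_{j-1}$. The coincidence of the foliations means that
\begin{equation}\label{tangent}
\det(G'e_i,e_j)=0 .
\end{equation}
Suppose there are rough indices $k$ between $i$ and $j$. Their foliations are transversal to one another and to that of $i$. We have $dz_k=2\rho_ke_k\,d\theta_k-dz_{k-1}$. So the left side of \eqref{tangent} and the $\nabla\theta_k$ are polynomials in these $\rho_k(\theta_k)$, with $C^1$ coefficients. A change of $\rho_k$ changes $G'e_i$ by a nonzero vector tangent to the $k$-th foliation. Hence the derivative $c_k$ of \eqref{tangent} in $\rho_k$ does not vanish. By Lemma \ref{Lip}, the $\rho_k$ are locally Lipschitz.

Suppose that they are locally $C^{l-1,1}$. Differentiate \eqref{tangent} $l$ times along the lines $\theta_i={\rm const}$, on which $e_i$ and $e_j$ are constant. We get, almost everywhere,
\[
\sum_k c_k\,(d\theta_k(e_i))^l\,\rho_k^{(l)}(\theta_k)=g,
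\]
where $g$ and the coefficients are Lipschitz and $\theta_k\in C^{1,1}$. Solve for one $\rho_k^{(l)}$ and average over the level curves of $\theta_k$, as in Lemma \ref{Lip}. The other terms become integrals of bounded functions against Lipschitz kernels. So $\rho_k^{(l)}$ is locally Lipschitz. By induction these mirrors are $C^\infty$, a contradiction.

Thus there are no rough indices between $i$ and $j$, and $G$ is smooth. It sends the tangent lines of mirror $i$ to lines, so $\theta_i$ is a root of the cubic $\det(G'e,G''(e,e))$. If this cubic is not identically zero, then on some open set $\theta_i$ is a simple root of it or of one of its derivatives in $\theta$. Then $\theta_i$ is smooth there, and $i$ is not rough.

Therefore $G$ is affine. By Proposition \ref{formal}, it is a composition of symmetries, possibly empty. It maps mirror $i$ to mirror $j$, so $z_j=G(z_{i-1})$ and $\mu_j=-\mu_i$. This contradicts $\mu>0$.
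\end{proof}

\section{The case of a singular curve}

Now let $\Gamma$ be any closed convex curve, and put $e(\varphi)=(\cos\varphi,\sin\varphi)$. For all but countably many $\varphi$, the supporting line with direction $e(\varphi)$ meets $\Gamma$ at a single point $\gamma(\varphi)$. We have $d\gamma=e\,ds$ with a positive measure $ds$. Let $R(\varphi)\,d\varphi$ be its absolutely continuous part. We call $\Gamma$ {\it almost smooth} if almost all directions are covered by countably many measurable sets, on each of which $R$ agrees with a $C^\infty$ function.

No condition is imposed on the singular part of $ds$. In particular, $\Gamma$ may have infinitely many corners and segments. The generic convex curve is $C^1$ and strictly convex with curvature zero almost everywhere \cite{Zam}. It therefore has $R=0$ and is almost smooth.

\begin{thm}\label{singular}
If $\Gamma$ is almost smooth, the periodic points whose orbits are not corner orbits have measure zero.
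\end{thm}
\begin{proof}
Write $z=\gamma(\varphi)-te(\varphi)$, $t>0$. The supporting lines with directions in a null set cover a null set. If $\gamma$ is differentiable at $\varphi$, then $\varphi$, $t$ and $F$ are differentiable at $z$, and $F$ has Jacobian 1. Being injective, $F$ pulls null sets back to null sets.

Let $S$ be a set of period $n$ points of positive measure. We may assume that on $S$ all these derivatives exist along the orbit, and that $\gamma'(\varphi_k)=R_k(\varphi_k)e(\varphi_k)$ with smooth functions $R_k$. On $S$, the derivatives of $z_k$, $e(\varphi_k)$, $t_k^{\pm1}$ and $R_k^{(l)}(\varphi_k)$ are the same polynomials in these quantities as for smooth mirrors with radii of curvature $R_k$. If such a polynomial vanishes on a subset of $S$, its derivatives vanish at the density points of that subset.

By iteration, almost every $z\in S$ has two properties. First, each $R_k$ is either positive or zero to infinite order at $\varphi_k$, so it defines a positive formal reflection or a symmetry. Second, the composition of these formal maps is the identity. By Proposition \ref{formal}, all $R_k(\varphi_k)$ vanish. Hence $F'=-{\rm id}$ along the orbit, $n$ is even, and $\sum(-1)^k\gamma(\varphi_k)=0$ on $S$.

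Let $z$ be such a point and a density point of $S$. Take $z'\in S$ tending to $z$ in a limit direction $v$ transversal to all $e_k=e(\varphi_k)$. The increment of $\varphi_k$ is nonzero and has the sign of $(-1)^k\det(e_k,v)$. By convexity, the increment of $\gamma(\varphi_k)$ is $\lambda_k(e_k+o(1))$, where $\lambda_k$ is zero or has that same sign. Therefore
\[
0=\sum(-1)^k\lambda_k\bigl(\det(e_k,v)+o(1)\bigr)=\sum|\lambda_k|\bigl(|\det(e_k,v)|+o(1)\bigr).
\]
So all $\lambda_k$ vanish for $z'$ close to $z$. Each $\gamma(\varphi_k)$ then has two distinct supporting lines, that is, it is a corner.
\end{proof}

\end{document}
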